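\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\sssec}{\subsubsection{}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Dmod}{\on{D-mod}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\LS}{\on{LS}}
\newcommand{\Fun}{\on{Fun}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\uHom}{\underline{\on{Hom}}}
\newcommand{\Nilp}{\on{Nilp}}
\newcommand{\coact}{\on{coact}}
\newcommand{\oblv}{\on{oblv}}
\newcommand{\Gcheck}{\check{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
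\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\title{Simple Supercuspidal Geometric Langlands Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a wildly ramified case of the global de Rham geometric Langlands conjecture, for every simple adjoint group and every smooth projective complex curve. The geometric side consists of D-modules equivariant against an affine generic character of the pro-unipotent Iwahori subgroup at one point. The spectral side consists of quasi-coherent sheaves on the stack of local systems with a fixed singularity of slope $1/h$. The proof uses neither the unramified equivalence nor Whittaker coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation}

\sssec
Let $X$ be a smooth, projective, connected complex curve. Without ramification, the de Rham geometric Langlands conjecture is now a theorem \cite{GLC}: for a reductive group $G$,
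$$
\Dmod(\Bun_G)\simeq \on{IndCoh}_{\Nilp}(\on{LocSys}_{\Gcheck}).
$$

\sssec
The next problem is to allow level structure at a point $x_0\in X$. In the tame case, F\ae rgeman \cite{Fae} constructs Hecke eigensheaves and, granting a factorizable local input, a spectral action. Nam \cite{Nam} establishes factorization versions of the three local equivalences at Iwahori level. These are intended as steps toward a global ramified equivalence, along the lines of \cite{GLC}.

\sssec
For wild ramification and non-abelian $G$, the closest results that we know concern $X=\mathbb{P}^1$. Arinkin and Fedorov \cite{AF} prove an equivalence in rank two when the moduli space of connections is a surface. For general groups, the correspondence is understood in rigid situations, such as the Frenkel--Gross connection \cite{FGr,HNY,Zhu,Yi} and its epipelagic analogues \cite{CY}.

\sssec
Here we prove a global ramified equivalence in every genus and every Dynkin type. As in \cite{Nam}, there is one ramified point. We replace the Iwahori subgroup by its pro-unipotent radical together with an affine generic character. This is the level structure of the simple supercuspidal representations of \cite{GR}. The local systems that occur are all irreducible, so the statement involves no singular support condition.

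\subsection{Main Results}

\sssec
Let $G$ be simple and adjoint, with Coxeter number $h$, and put $U=X\setminus x_0$. Let $I^+$ be the pro-unipotent Iwahori subgroup at $x_0$, and let $\psi:I^+\to\mathbb{G}_a$ be affine generic. We write $\Dmod_\psi(\Bun_G^{I^+})$ for the DG category of D-modules with $(I^+,\psi)$-level structure.

For $c\in\CC^\times$, let $\tau_c$ be the $\Gcheck$-connection
$$
d+\Big(\sum_i\check f_i+c\,t^{-1}\check e_\theta+\frac{\rho}{h}\Big)\frac{dt}{t}
$$
on the punctured disc at $x_0$. Here $\check f_i$ are the negative simple root vectors, $\check e_\theta$ is a highest root vector, and $\rho$ is the half-sum of the positive coroots of $\Gcheck$. This is the formal type of the Frenkel--Gross connection at its irregular point. Let $\LS_c$ be the stack of $\Gcheck$-connections on $U$ with formal type $\tau_c$.

Throughout, $c$ is the nonzero scalar attached to $\psi$ by the Feigin--Frenkel isomorphism (Lemma \ref{center}). Every $c\in\CC^\times$ arises in this way.

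\begin{thm}\label{Theorem action}
The Hecke action at the points of $U$ extends uniquely to an action of $\QCoh(\LS_c)$ on $\Dmod_\psi(\Bun_G^{I^+})$.
\end{thm}

\begin{thm}\label{Theorem main}
There is a $\QCoh(\LS_c)$-linear equivalence
$$
\mathbb{L}_G^\psi:\Dmod_\psi(\Bun_G^{I^+})\overset{\simeq}{\longrightarrow}\QCoh(\LS_c).
$$
\end{thm}

\begin{cor}\label{Corollary}
For every $\sigma\in\LS_c(\CC)$, the category of Hecke eigen-objects with eigenvalue $\sigma$ is equivalent to $\on{Vect}$. It is generated by a holonomic D-module with nilpotent singular support, which is nonzero on every component of $\Bun_G^{I^+}$.
\end{cor}

\begin{rem}
Linearity determines $\mathbb{L}_G^\psi$ up to a shifted line bundle, and we do not fix a Whittaker normalization. We do not prove the tame conjecture discussed in \cite{Nam}. Nor do we treat deeper level structures, for which our dimension estimate on the nilpotent cone is not available.
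\end{rem}

\subsection{The Structure of the Paper}

\sssec
Section \ref{Section characters} introduces the two sides and their geometry.

\sssec
Section \ref{Section action} proves Theorem \ref{Theorem action}. As in \cite{Ga2} and \cite{Fae}, Kac--Moody localization supplies enough eigen-objects. The difficulty is that $U$ is not proper. We overcome it using the fact that the torus orbit of $\psi$ is closed.

\sssec
Section \ref{Section microlocal} contains two microlocal estimates. The first extends the nilpotence theorem of \cite{AGKRRV} to algebraic families of eigensheaves, by the same geometric argument. The second shows that the delta module $\delta$ at a general bundle is clean.

\sssec
Section \ref{Section equivalence} proves Theorem \ref{Theorem main}. The two estimates show that the endomorphism algebra $A$ of $\delta$, relative to the space of local systems, is a vector bundle with $A\simeq A^\vee$ as $A$-modules. Its only global sections are the scalars. These two facts force its trace form to be nondegenerate, and the topology of $\LS_c$ then makes it a matrix algebra.

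The plan of controlling an endomorphism algebra and then using simple connectivity comes from parts IV and V of \cite{GLC}. The trace argument replaces the use of generic opers there. It is a global form of the Euler class criterion for semisimplicity of Frobenius algebras \cite{Ab}.

\section{Main Characters}\label{Section characters}

\subsection{Local Data}
We first record what makes the ramification at $x_0$ elliptic. DG categories are presentable and functors between them are continuous. A complex is called coherent if it is bounded with coherent cohomology.

\sssec
Fix a rational function $t$ that is a coordinate at $x_0$, and a maximal torus and Borel subgroup $T\subset B\subset G$. Give $\mathfrak{g}((t))$ the principal grading, in which $t^me_\alpha$ has degree $\on{ht}(\alpha)+mh$. The subgroups $I\supset I^+\supset I^{++}$ correspond to degrees $\geq0$, $\geq1$ and $\geq2$. Put $\mathfrak{i}=\on{Lie}(I)$ and $\mathbf{V}=I^+/I^{++}$. We use the same notation, with checks, for $\Gcheck$.

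The functional $\psi\in\mathbf{V}^*$ is \emph{generic}, meaning that it is nonzero on each affine simple root line. Under the residue pairing it corresponds to $\Psi\,dt/t$ with $\Psi$ of degree $-1$, and $\on{Lie}(I^+)^\perp=\mathfrak{i}\,dt/t$.

The weights of $T$ on $\mathbf{V}$ generate its character lattice as a monoid. Hence
\begin{equation}\label{closed orbit}
T\longrightarrow\mathbf{V}^*,\quad b\mapsto b\cdot\psi,\quad\text{is a closed embedding.}
\end{equation}

\sssec
Let $\epsilon\in\{0,1\}$, so that an $\epsilon$-connection is a Higgs field or a connection. We say that it is \emph{generic at $x_0$} if, in some trivialization on the disc, it lies in $\epsilon d+(\Psi'+\mathfrak{i})\,dt/t$ with $\Psi'$ generic of degree $-1$. In families, the coordinates of $\Psi'$ are required to be units.

\begin{lem}\label{elliptic}
Consider $G$-bundles or $\Gcheck$-bundles on $X$ with an $\epsilon$-connection that is generic at $x_0$ and has poles bounded by a fixed divisor $D$.
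\begin{enumerate}
\item[(a)] Over any field, no reduction to a proper parabolic on the punctured disc is preserved.
\item[(b)] The underlying bundles form a bounded family.
\item[(c)] Given two families over $\CC[[s]]$, every isomorphism between them over $\CC((s))$ extends over $\CC[[s]]$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the notation for $G$.

(a) Conjugation by $t^{\check\rho/h}$ brings the operator to the form
$$
\epsilon d+\big(t^{-1/h}\Psi'_0+O(1)\big)\,dt/t,\qquad \Psi'_0=\Psi'|_{t=1}.
$$
By \cite{Ko}, $\Psi'_0$ is regular semisimple, and $\check\rho(e^{2\pi i/h})$ acts on its centralizer $T'$ as a Coxeter element $w$. Specialize an invariant parabolic at $t=0$. The result contains $\Psi_0'$, and hence $T'$. By Galois invariance it is normalized by $w$. A Coxeter element lies in no proper parabolic subgroup of the Weyl group, so the parabolic is $G$.

(b) Suppose that the Harder--Narasimhan coweight of $E$ pairs with a simple root to more than $\max(0,\deg\omega_X(D))$. For the corresponding maximal parabolic reduction, all slopes of $(\mathfrak{g}/\mathfrak{p})_E\otimes\omega_X(D)$ are negative. Its second fundamental form therefore vanishes, contradicting (a).

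(c) Complete the surface $X_{\CC[[s]]}$ at the generic point of its special fiber. By the Cartan decomposition, the isomorphism becomes $s^\lambda$ in suitable trivializations. Both connection matrices are integral, so modulo $s$ they lie in the parabolics defined by $\pm\lambda$. By (a), $\lambda=0$. The isomorphism thus extends outside codimension two, and then everywhere because $G$ is affine.
\end{proof}

\begin{lem}\label{rigid}
Write $\tau=\tau_c$, and let $Z$ be the center of $\Gcheck$.
\begin{enumerate}
\item[(a)] The adjoint connection gives bijections $\check{\mathfrak{g}}((t))\to\check{\mathfrak{g}}((t))\,dt$ and $\on{Lie}(\check I^+)\to\check{\mathfrak{i}}\,dt/t$. The automorphism group scheme of $\tau$ is $Z$.
\item[(b)] Over any $\CC$-algebra, $\check I^+$ acts simply transitively on $\tau+\check{\mathfrak{i}}\,dt/t$.
\item[(c)] Over an algebraically closed field, every lift to $\Gcheck$ of the $\Gcheck/Z$-connection induced by $\tau$ is isomorphic to $\tau$.
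\end{enumerate}
\end{lem}

\begin{proof}
Compare \cite{FGr}. Let $\check\Psi$ be the term of degree $-1$ in $\tau$, and let $\mathfrak{s}$ and $\mathfrak{m}$ be the kernel and image of $\on{ad}\check\Psi$. They are graded and complementary, $\mathfrak{s}$ is abelian, and $\mathfrak{s}_0=0$. We have
$$
\nabla_{t\partial_t}=\frac{\deg}{h}+\on{ad}\check\Psi.
$$
On $\mathfrak{s}_j$ this is multiplication by $j/h$. On $\mathfrak{m}$ its leading term is an isomorphism $\mathfrak{m}_{j+1}\to\mathfrak{m}_j$. This gives the two bijections.

Horizontal endomorphisms in a faithful representation form a finite-dimensional space, whose formation commutes with base change. So $\on{Aut}(\tau)$ is an algebraic group. In the ramified gauge used above, an automorphism centralizes the exponential torus, so it is a constant element of $T'$. Descent gives $\on{Aut}(\tau)=(T')^w$. This group has order $\det(1-w)=|Z|$, so it equals $Z$.

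For (b), remove the $\mathfrak{m}_j$-component of a perturbation of $\tau$ using $\exp(\mathfrak{m}_{j+1})$, for $j=0,1,\dots$ in turn. Then remove the $\mathfrak{s}$-component using $\exp(\mathfrak{s}_{\geq1})$. The action is free because $Z\cap\check I^+=1$.

For (c), the automorphism group of the $\Gcheck/Z$-connection likewise has order $|Z|$, and $\on{Aut}(\tau)$ maps to it trivially. Its boundary map to the group of $Z$-torsors on the punctured disc is therefore injective, hence bijective. So twisting by a $Z$-torsor does not change the isomorphism class of $\tau$.
\end{proof}

\subsection{Main Characters on the Geometric Side}

\sssec
Let $g$ be the genus of $X$. Put
$$
\cB=\Bun_G^{I^+},\qquad \widetilde{\cB}=\Bun_G^{I^{++}},\qquad n=\dim\cB=(g-1)\dim G+\dim B.
$$
Automorphism groups of points of $\cB$ embed in $I^+$, so they are unipotent.

\begin{defn}
The category $\cC=\Dmod_\psi(\cB)$ consists of the $(\mathbf{V},\exp\psi)$-equivariant D-modules on the $\mathbf{V}$-torsor $\widetilde{\cB}\to\cB$.
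\end{defn}

Equivalently, these are modules over a sheaf $\mathcal{D}_\psi$ of twisted differential operators on $\cB$. We write $\on{ind}:\QCoh(\cB)\to\cC$ for the left adjoint of the forgetful functor.

\sssec\label{quasi-compact}
The stalk of an object of $\cC$ at a geometric point $y$ vanishes unless $\psi$ is trivial on $\on{Aut}(y)$. By Serre duality, this triviality means that $y$ carries a Higgs field that is regular on $U$ and lies in $(\Psi+\mathfrak{i})\,dt/t$. By Lemma \ref{elliptic}(b), all such points lie in a quasi-compact open $\cB_0\subset\cB$. Thus
$$
\cC=\Dmod_\psi(\cB_0).
$$
The stabilizers are unipotent, so by \cite{DG} the category $\cC$ is compactly generated and its compact objects are the coherent ones. Its dual is $\Dmod_{-\psi}(\cB)$. The same description of compact objects holds after tensoring with $\QCoh$ of a smooth algebraic space of finite type.

\sssec
If $g=0$, then $\cC=0$. Indeed, the invariant of degree $h$ of a Higgs field as above would be a nonzero section of $\omega_X^h((h+1)x_0)$, which has degree $1-h$. In this case $n<0$, so the dimension count in Proposition \ref{Y} shows that $\LS_c$ is empty. \emph{From now on we assume $g\geq1$.}

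\sssec\label{very stable}
Let $\Nilp\subset T^*\cB$ be the cone of nilpotent Higgs fields. It is pulled back from $\Bun_G^I$, since a nilpotent element of $\mathfrak{b}$ lies in $\mathfrak{n}$. The nilpotent cones of $\Bun_G$ and $\Bun_G^I$ are isotropic \cite{Gi,BKV}, so $\dim\Nilp\leq n$.

Consequently the open substack $\cB^{\on{vs}}$ of \emph{very stable} points, over which $\Nilp$ is the zero section, is dense. Its points have no automorphisms: an infinitesimal automorphism times a holomorphic one-form is a nilpotent Higgs field.

\begin{lem}\label{very good}
For $a>0$, the locus of $y\in\cB$ with $\dim\on{Aut}(y)=a$ has codimension greater than $a$. The same holds for $\check{\cB}=\Bun_{\Gcheck}^{\check I^+}$.
\end{lem}

\begin{proof}
We must show that the pairs $(y,\xi)$ with $0\neq\xi\in\on{Lie}\on{Aut}(y)$ form a stack of dimension less than $n$. Let $\mathcal{N}$ classify bundles with a nonzero nilpotent section $\xi$ of the adjoint bundle. Multiplication by a one-form embeds $\mathcal{N}$ in the nilpotent cone of $\Bun_G$, so $\dim\mathcal{N}\leq\dim\Bun_G$.

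If $g\geq2$, the inequality is strict. Indeed, the divisor of the form can move, and the product determines that divisor up to finitely many choices.

If $g=1$, translations of $X$ show that the locus $\xi(x_0)=0$ is nowhere dense in $\mathcal{N}$. Away from this locus, $\xi(x_0)\in\mathfrak{n}$ is a proper closed condition on the level structure.
\end{proof}

\sssec\label{torsion-free}
Thus $\cB$ is very good in the sense of \cite[\S1.1]{BD}. On a smooth chart, $T^*\cB$ is a local complete intersection, and each of its components dominates a component of the chart. For a vector bundle $\mathcal{V}$, the associated graded of $\on{ind}(\mathcal{V})$ is the Koszul resolution of $\cO_{T^*\cB}\otimes\mathcal{V}$. Hence $\on{ind}(\mathcal{V})$ lies in the heart and is $\cO$-torsion-free.

\sssec
Let $K\supset\CC$ be an algebraically closed field. Given distinct $w_1,\dots,w_m\in U(K)$ and irreducible representations $W_j$ of $G$, let $\mathcal{V}_w$ be the vector bundle on $\cB_K$ with fiber $\bigotimes_j(W_j)_{E,w_j}$ at $E$.

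\begin{lem}\label{generators}
The category $\QCoh(\cB_0)$ is generated by vector bundles. It is also generated by the direct images of the bundles $\mathcal{V}_w$, for varying $K$, $w_j$ and $W_j$.
\end{lem}

\begin{proof}
The map $\cB\to\Bun_{GL(\mathfrak{g})}$ is quasi-affine. For $l'\gg l\gg0$, the two vector bundles $H^0(X,\mathfrak{g}_E(lx_0))$ and $H^0(X,\mathfrak{g}_E(l'x_0))$ therefore define a quasi-affine map from $\cB_0$ to a product of classifying stacks of general linear groups, by the Kronecker module embedding \cite{AK}. So tensor products of these bundles and their duals generate.

By Serre duality, such a product is a shift of $\Gamma(X^m,\mathfrak{g}_E^{\boxtimes m}\otimes L)$ for a line bundle $L$ on $X^m$. The category $\QCoh(X^m)$ is generated by the structure sheaves of geometric points, so we may replace $L$ by one of these. Finally, a factor $\mathfrak{g}_{E,x_0}$ can be dropped, since on $\cB$ it is an extension of trivial bundles.
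\end{proof}

\subsection{Main Characters on the Spectral Side}

\begin{defn}
Let $\cY$ classify a point of $\check{\cB}$ together with a connection on $U$ that lies in $\tau+\check{\mathfrak{i}}\,dt/t$ with respect to the level structure.
\end{defn}

By Lemma \ref{rigid}(b), $\cY$ also classifies connections on $U$ equipped with an isomorphism to $\tau$ on the punctured disc. Changing this isomorphism by an element of $Z$ gives an isomorphic object. Therefore
$$
\LS_c=\cY\times\on{pt}/Z.
$$
We write $\sigma$ for the universal connection, and $V_\sigma$ for the connection attached to a representation $V$ of $\Gcheck$.

\begin{prop}\label{Y}
The space $\cY$ is a smooth, separated algebraic space of finite type and dimension $2n$. Its tangent complex is $\Gamma_{\on{dR}}(U,\check{\mathfrak{g}}_\sigma)[1]$, and its canonical bundle is trivial. It is connected and simply connected, and every Azumaya algebra on it is split.
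\end{prop}

\begin{proof}
The map $\cY\to\check{\cB}$ is affine of finite type. By Lemma \ref{elliptic}(b) and (c), $\cY$ is of finite type and separated. Its points have no automorphisms.

Let $\mathcal{T}$ be the bundle of infinitesimal automorphisms preserving the level structure. The deformation complex is
$$
\Gamma\big(X,\ \mathcal{T}\overset{\nabla}{\to}\mathcal{T}^\vee\otimes\omega_X\big).
$$
By Lemma \ref{rigid}(a), it equals $\Gamma_{\on{dR}}(U,\check{\mathfrak{g}}_\sigma)$ and has no $H^0$. It has no $H^2$ because $U$ is affine. Its $H^1$ has dimension $-2\chi(\mathcal{T})=2n$, and Serre duality gives it a nondegenerate alternating form. This proves the first two sentences.

Let $\check{\cB}^\circ$ be the open locus without automorphisms. Its preimage $\cY^\circ$ is an affine space bundle over it. Over a point with an $a$-dimensional automorphism group, the fiber of $\cY$ has dimension at most $n+a$. By Lemma \ref{very good}, $\cY^\circ$ is dense in $\cY$, and the complement of $\check{\cB}^\circ$ has codimension at least two. Hence $\cY^\circ$ and $\check{\cB}$ have the same $\pi_0$, $\pi_1$ and $H^2(-,\mu_m)$.

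The stack $\check{\cB}$ has the homotopy type of the space of based maps $X\to B\Gcheck$, which fibers over $\Gcheck^{2g}$ with fiber $\Omega\Gcheck$. It is thus connected and simply connected, and $\pi_2$ is generated by the Schubert line in the affine Grassmannian. There is a line bundle on $\Bun_{\Gcheck}$ of degree one on that line. (For the homotopy type and the line bundle, see \cite{Te}.)

So $H^2(\cY^\circ,\mu_m)$ is spanned by a Chern class, and $\on{Br}(\cY^\circ)=0$. Since $\cY$ is smooth, $\pi_1(\cY^\circ)\to\pi_1(\cY)$ is surjective and $\on{Br}(\cY)\to\on{Br}(\cY^\circ)$ is injective.
\end{proof}

\subsection{Hecke Functors}

\sssec
We regard $\Dmod(U)$ as left D-modules under tensor product, and put $\Gamma_{\on{dR}}(U,-)=\Hom(\cO_U,-)$. Let $\cR$ be the universal symmetric monoidal DG category equipped with a tensor functor
$$
\Rep(\Gcheck)\longrightarrow\cR\otimes\Dmod(U),\qquad V\mapsto V_{\on{univ}}.
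$$
This is the Ran space version of $\Rep(\Gcheck)$; see \cite{AGKRRV}. By universality, it is generated under colimits and tensor products by the objects $(\on{id}\otimes\varphi)(V_{\on{univ}})$, where $V$ is finite-dimensional and $\varphi:\Dmod(U)\to\on{Vect}$.

Geometric Satake makes $\cC$ an $\cR$-module. The object $V_{\on{univ}}$ acts by the Hecke functor $H_V:\cC\to\cC\otimes\Dmod(U)$, whose fiber at $u\in U$ we denote by $H_{V,u}$.

A family of connections parametrized by $S$ gives a tensor functor $\cR\to\QCoh(S)$. A \emph{Hecke eigen-object} for this family is an $\cR$-linear functor $\QCoh(S)\to\cC$. Its underlying object is the image of $\cO_S$.

\begin{lem}\label{Hecke}
\begin{enumerate}
\item[(a)] If $F$ is coherent, then $H_{V_1}\cdots H_{V_m}(F)$ is coherent over $\mathcal{D}_\psi\otimes\cO_{U^m}$. A D-module with this coherence property has no nonzero subquotient supported over a proper closed subset of $U^m$.
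\item[(b)] The functors $H_V$ are t-exact on holonomic objects.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The object $H_V(F)$ is a proper direct image, relative to $U$, of a module that is locally $F\boxtimes\on{IC}_V\boxtimes\cO_U$. Iterating gives the first claim. For the second, the annihilator in $\cO(U^m)$ of such a subquotient is a nonzero ideal stable under derivations, hence the unit ideal.

(b) We combine an affineness argument, as in \cite{Be}, with hard Lefschetz, as in \cite{Ga1}. By (a), restriction to $u$ commutes with taking cohomology, so it suffices to treat $\Phi=H_{V,u}$. We may assume that $V$ is self-dual, so that $\Phi$ is self-adjoint.

Any bounded part of the Hecke stack at $u$ is affine over $\widetilde{\cB}\times\widetilde{\cB}$. The kernel of $H_{V',u}$ is therefore bounded above, uniformly in $V'$. Tensor product and direct image on $\cB_0$ have finite amplitude \cite{DG}. Hence the amplitude of $\Phi^m$ is bounded above independently of $m$.

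For $F$ simple holonomic, relative hard Lefschetz \cite{Mo} gives $H^{-j}\Phi(F)\simeq H^j\Phi(F)$. Let $[-a,a]$ be the exact amplitude of $\Phi$ on holonomic modules. Then $H^a\Phi$ is right exact, with right adjoint $H^{-a}\Phi$. If $F'$ is a simple quotient of $H^a\Phi(F)$, adjunction gives $H^{-a}\Phi(F')\neq0$, and so $H^a\Phi(F')\neq0$. Repeating this, $H^{ma}\Phi^m=(H^a\Phi)^m$ is nonzero for every $m$. Thus $a=0$.
\end{proof}

\section{The Spectral Action}\label{Section action}

\subsection{Uniqueness}
Put $\cQ=\QCoh(\LS_c)$. We show here that extending an $\cR$-action to $\cQ$ is a property, not extra structure.

\sssec
Let $\cA=\cR\otimes\cQ$, and view $\cQ$ as an $\cA$-algebra. For finite-dimensional representations $V,V'$ of $\Gcheck$, set
$$
M(V,V')=\Gamma_{\on{dR}}(U,V_{\on{univ}}\otimes V'_\sigma)\in\cA.
$$
These are the multiplicity objects of a commutative algebra $\mathbf{M}\in\cA\otimes\Rep(\Gcheck^2)$. Namely, $\mathbf{M}$ is the image of the unit under the right adjoint of $\cA\otimes\Rep(\Gcheck^2)\to\cA\otimes\Dmod(U)$. Since $\Gamma_{\on{dR}}$ is continuous, this construction commutes with base change in $\cA$.

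Let $\cA'$ be a commutative $\cA$-algebra. An $\cA$-algebra map $\cQ\to\cA'$ is an isomorphism between the two tensor functors $\Rep(\Gcheck)\to\cA'\otimes\Dmod(U)$. Equivalently, it is a factorization of their product through $\Rep(\Gcheck)$, the category of $\cO_{\Gcheck}$-modules in $\Rep(\Gcheck^2)$. By adjunction,
\begin{equation}\label{universal}
\on{Maps}_{\cA}(\cQ,\cA')=\on{Maps}_{\on{ComAlg}(\cA'\otimes\Rep(\Gcheck^2))}(\cO_{\Gcheck},\mathbf{M}).
\end{equation}

\begin{prop}\label{epi}
\begin{enumerate}
\item[(a)] The images of the $M(V,V')$ in $\QCoh(\LS_c\times\LS_c)$ are perfect. The sheaf $\Delta_*\cO$ is obtained from their duals by tensor products, retracts and colimits.
\item[(b)] The functor $\cQ\otimes_{\cR}\cQ\to\cQ$ is an equivalence. Hence restriction from $\cQ$-modules to $\cR$-modules is fully faithful.
\end{enumerate}
\end{prop}

\begin{proof}
On $\cY\times\cY$, the connection defining $M(V,V')$ is constant on the punctured disc. Choose there a pair of good lattices \cite{De}, so that $\nabla$ is bijective on the quotients by them. Then $M(V,V')$ is the cohomology of a two-term complex of vector bundles on $X$, so it is perfect. Its Tor-amplitude lies in $[0,1]$ because $U$ is affine, so its dual is connective.

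It follows that the functor $R\mapsto R\otimes\mathbf{M}$ on commutative algebras in $\QCoh(\LS_c^2)$ preserves limits. Its left adjoint sends the free algebra on $(V\boxtimes V')^*$ to $\on{Sym}(M(V,V')^\vee)$, and so commutes with base change. Let $J$ be the value of this left adjoint on $\cO_{\Gcheck}$. Using the bar resolution of $\cO_{\Gcheck}$ by free algebras, we see that $J$ is built as in (a). In particular it is connective. By \eqref{universal},
$$
\cQ\otimes_{\cR}\cQ\simeq J\text{-mod},
$$
and $\on{Spec}J$ is the derived stack of horizontal isomorphisms on $U$ between the two universal connections.

It remains to see that the diagonal $\LS_c\to\on{Spec}J$ is an isomorphism. It is so on classical points, by Lemma \ref{rigid}(a). The tangent complexes of both sides relative to $\LS_c^2$ are $\Gamma_{\on{dR}}(U,\check{\mathfrak{g}}_\sigma)$, by Proposition \ref{Y}, and the diagonal identifies them. Thus $J=\Delta_*\cO$.
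\end{proof}

\subsection{Properness}
The following proposition substitutes for properness of $U$. It applies equally to $\psi$ and $-\psi$.

\begin{prop}\label{proper}
Let $S\to\cY$ be \'etale with $S$ affine, and let $F\in\cC$ be coherent. Then $\Gamma_{\on{dR}}(U,H_V(F)\otimes V'_\sigma)$ is coherent over $\mathcal{D}_\psi\otimes\cO_S$.
\end{prop}

\begin{proof}
Let $j$ denote $U\to X$ and its base changes. Since $X$ is proper, it suffices to show that $j_*(H_V(F)\otimes V'_\sigma)$ is coherent. Here and below, D-modules have coefficients in $\cO_S$.

\emph{Step 1.} Let $N$ be holonomic on $Z_1\times U$, with $Z_1$ smooth and affine. We claim that $j_*(N\otimes V'_\sigma)$ is coherent.

Work near $x_0$. Choose an $\cO$-coherent generating subsheaf $N_0\subset j_*N$, and let $L\subset j_*V'_\sigma$ be the lattice given by the universal bundle. The quotient of $j_*(N\otimes V'_\sigma)$ by the submodule generated by $t^{-m}N_0\otimes L$ is $t$-power torsion. It can therefore be computed after flat base change to the $t$-adic completion. There, Lemma \ref{rigid}(b) identifies $(V'_\sigma,L)$ with the constant family $V'_\tau$ and its standard lattice. Since $\tau$ is algebraic, $j_*(N\otimes V'_\tau)$ is holonomic. So the quotient vanishes for $m\gg0$.

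\emph{Step 2.} Let $\on{Fl}_X$ classify a point $u\in X$, a bundle trivialized off $u\cup x_0$, and an $I^{++}$-level structure at $x_0$. Over $U$ it is $\on{Gr}_{G,U}\times LG/I^{++}$. Put
$$
\mathcal{K}=j_*\big((\on{IC}_V\boxtimes\exp\psi)\otimes V'_\sigma\big),
$$
where $\exp\psi$ is supported on $I^+/I^{++}$. By Step 1, $\mathcal{K}$ is coherent.

Let $\mathcal{G}=T\ltimes\mathcal{G}^+$ be the group of arcs along $u\cup x_0$ whose restriction to the disc at $x_0$ lies in $I=T\ltimes I^+$. Let $\widehat{\cB}\to\Bun_G^I\times X$ be the corresponding $\mathcal{G}$-torsor. Up to a shift, $j_*(H_V(F)\otimes V'_\sigma)$ is the direct image of the twisted product $F\widetilde\boxtimes\mathcal{K}$ along
$$
\widehat{\cB}\times_X^{\mathcal{G}^+}\on{Fl}_X\overset{q}{\longrightarrow}\widehat{\cB}\times_X^{\mathcal{G}}\on{Fl}_X\longrightarrow\widetilde{\cB}\times X.
$$
The second map is ind-proper, since its fibers classify modifications with Iwahori structure. So it suffices to show that $q_*(F\widetilde\boxtimes\mathcal{K})$ is coherent.

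\emph{Step 3.} The map $q$ is a $T$-torsor. By smooth base change, we must prove the coherence of $\on{pr}_*\on{act}^!(F\boxtimes\mathcal{K})$, where
$$
\on{act},\on{pr}:T\times\widetilde{\cB}\times\on{Fl}_X\longrightarrow\widetilde{\cB}\times\on{Fl}_X
$$
are the diagonal action and the projection. Locally on $\cB$, write $\widetilde{\cB}=\cB\times\mathbf{V}$. By the equivariance of $F$, and after inverting $b$ if necessary,
$$
\on{act}^!(F\boxtimes\mathcal{K})=\exp\langle b\cdot\psi,v\rangle\otimes N',\qquad b\in T,\ v\in\mathbf{V},
$$
with $N'$ coherent on $T\times\cB\times\on{Fl}_X$. The Fourier transform along $\mathbf{V}$ of its image under $\on{pr}_*$ is the direct image of $N'$ along $T\to\mathbf{V}^*$. This is coherent by \eqref{closed orbit}.
\end{proof}

\subsection{Reduction to Generation by Eigen-objects}

\sssec
Let $\on{Eig}=\Fun_{\cR}(\cQ,\cC)$. This is a $\cQ$-module. Evaluation at the structure sheaf gives an $\cR$-linear functor $\oblv:\on{Eig}\to\cC$.

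\begin{prop}\label{fully faithful}
The functor $\oblv$ is fully faithful.
\end{prop}

\begin{proof}
\emph{Step 1.} Each $M(V,V')$ acts on $\cC\otimes\cQ$ by a functor that preserves limits. Indeed, the dual functor is given by the same formula for $-\psi$ and $V^*$. It preserves compact objects by Proposition \ref{proper}, so the original functor has a left adjoint.

\emph{Step 2.} We claim that $\oblv$ preserves limits. It is the composition
$$
\on{Eig}=\Fun_{\cA}(\cQ,\cC\otimes\cQ)\longrightarrow\cC\otimes\cQ\overset{\on{id}\otimes\Gamma}{\longrightarrow}\cC,
$$
and the second arrow is a right adjoint.

Commutative algebras in $\cA'\otimes\Rep(\Gcheck^2)$ are the algebras in $\cA'$ over a $\CC$-linear colored operad, with one color for each irreducible representation. Morphisms between them are also described by a colored operad. Let $\mathsf{E}$ be the symmetric monoidal DG category freely generated by a pair of such algebras, and $\mathsf{E}'$ the one freely generated by a morphism. Both are compactly generated by tensor products of the multiplicity objects.

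Formula \eqref{universal} says that $\cQ=\cA\otimes_{\mathsf{E}}\mathsf{E}'$, where $\mathsf{E}\to\cA$ classifies the pair $(\cO_{\Gcheck},\mathbf{M})$. So $\on{Eig}$ is the category of exact $\mathsf{E}^c$-linear functors $(\mathsf{E}')^c\to\cC\otimes\cQ$, where the superscript denotes compact objects. By Step 1, the objects of $\mathsf{E}^c$ act by functors that preserve limits. Limits in $\on{Eig}$ are therefore computed objectwise, which proves the claim.

\emph{Step 3.} Let $\ell$ be the left adjoint of $\oblv$. It is oplax $\cR$-linear, and we check that it is linear. The adjunction persists after tensoring with $\Dmod(U)$, so $\ell\otimes\on{id}$ commutes with the dualizable objects $V_{\on{univ}}$. It also commutes with $\on{id}\otimes\varphi$ for every $\varphi:\Dmod(U)\to\on{Vect}$. Thus $\ell$ commutes with the generators of $\cR$.

\emph{Step 4.} By Proposition \ref{epi}(b), composition with $\oblv$ is an equivalence
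$$
\Fun_{\cR}(\on{Eig},\on{Eig})=\Fun_{\cQ}(\on{Eig},\on{Eig})\overset{\simeq}{\longrightarrow}\Fun_{\cR}(\on{Eig},\cC).
$$
Its left adjoint is composition with $\ell$. Hence the counit $\ell\circ\oblv\to\on{id}$ is an isomorphism.
\end{proof}

\subsection{Construction of the Action}
It remains to produce enough eigen-objects. Choose a square root of $\omega_X$. It identifies critically twisted D-modules with ordinary ones, and it lifts $\check{\mathfrak{g}}$-opers to $\Gcheck$-connections.

\sssec
Let $\mathbb{M}_\psi$ be the critical level Kac--Moody module induced from the character of $\on{Lie}(I^+)$ given by $\psi$, with the sign chosen so that its localization lies in $\cC$. By \cite{FF}, the center at the critical level is the algebra of functions on opers on the punctured disc. We write these as
$$
\partial_t+\sum_i\check f_i+\sum_{i,m}v_{i,m}\,t^{-d_i-m}p_i.
$$
Here $d_1\leq\dots\leq d_{r-1}<d_r=h$ are the fundamental degrees, and the $p_i$ are Kostant's basis, with $p_r=\check e_\theta$.

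\begin{lem}[{\cite{Zhu}}]\label{center}
On $\mathbb{M}_\psi$, the element $v_{r,1}$ acts by a nonzero scalar $c$, homogeneous of degree $h$ in $\psi$. The other $v_{i,m}$ with $m\geq1$ act by zero. Over an algebraically closed field, an oper satisfying these equations has formal type $\tau_c$.
\end{lem}

\begin{proof}
The element $v_{i,m}$ has PBW order $d_i$ and principal degree $mh$. Elements of degree at least two kill the generating vector. So, after reordering, only monomials whose factors have degree at most one contribute. For $m\geq1$ this forces $m=1$, $d_i=h$, and $h$ factors of degree one. Thus $v_{r,1}$ acts by the value of its symbol at $\psi$. This is the top fundamental invariant of a cyclic element, which is nonzero \cite{Ko}.

In the adjoint group, the gauge transformation $t^\rho$ takes such an oper into $\tau_c+\check{\mathfrak{i}}\,dt/t$. Now apply Lemma \ref{rigid}(b) and (c).
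\end{proof}

\sssec
Fix $K$, $w_j$ and $W_j$ as in Lemma \ref{generators}. Let $P_w\in\cC\otimes\on{Vect}_K$ be the localization of $\mathbb{M}_\psi$ at $x_0$ and of the Weyl modules induced from the $W_j$ at the $w_j$. It is $\on{ind}$ applied to the twist of $\mathcal{V}_w$ by a fixed line bundle. So $P_w$ lies in the heart by \S\ref{torsion-free}, and the objects $P_w$ generate $\cC$ by Lemma \ref{generators}.

By \cite{FG}, the center acts on a Weyl module of highest weight $\lambda$ through the scheme of $\lambda$-regular opers. Over that scheme, the underlying connection extends to the disc. Let $\on{Spec}R$ be the scheme of opers on $U_K\setminus w$ that satisfy these conditions at the $w_j$ and the equations of Lemma \ref{center} at $x_0$. It is of finite type over $K$, and it carries a family $\sigma_R$ of connections on all of $U$.

\begin{prop}[{\cite{BD}}]\label{BD}
The centers act on $P_w$ through $R$. For every $m$, there are $R$-linear isomorphisms over $(U_K\setminus w)^m$
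$$
H_{V_1}\cdots H_{V_m}(P_w)\simeq P_w\otimes_R\big(V_{1,\sigma_R}\boxtimes_R\dots\boxtimes_RV_{m,\sigma_R}\big),
$$
compatible with composition, permutations and fusion.
\end{prop}

This is the Beilinson--Drinfeld eigen-property of localization. It is obtained by inserting the vacuum module at the moving points, and is independent of the modules at the fixed points. For the form with insertions, see \cite[\S9]{Fr} and part II of \cite{GLC}. For the present level structure, see \cite{Zhu} and \cite{Yi}.

\begin{proof}[Proof of Theorem \ref{Theorem action}]
Both sides of Proposition \ref{BD} are defined on $U_K^m$ and are coherent over $\mathcal{D}_\psi\otimes\cO_{U_K^m}$. By Lemma \ref{Hecke}(a), they lie in the heart, and the isomorphisms extend uniquely across the divisors $u_i=w_j$. Mapping spaces in the heart are discrete, so there are no higher coherences to supply. We obtain an $\cR$-linear functor $R\text{-mod}\to\cC$ that sends $R$ to $P_w$.

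The ring $R$ is Noetherian, so $R\text{-mod}$ is generated by the algebraic closures $K'$ of its residue fields. Each of these gives a point of $\LS_c$, by Lemma \ref{center}. The composition
$$
\cQ\longrightarrow\on{Vect}_{K'}\longrightarrow R\text{-mod}\longrightarrow\cC
$$
is an object of $\on{Eig}$ with underlying object $P_w\otimes_RK'$. Therefore the image of $\oblv$ generates $\cC$. By Proposition \ref{fully faithful}, $\oblv$ is an equivalence, so $\cC$ is a $\cQ$-module. Uniqueness is Proposition \ref{epi}(b).
\end{proof}

\section{Microlocal Estimates}\label{Section microlocal}

\subsection{Nilpotence in Families}

\sssec
Let $S$ be a smooth affine variety. A coherent complex $N$ of $\mathcal{D}_\psi\otimes\cO_S$-modules has a singular support
$$
\on{SS}(N)\subset T^*\cB\times S,
$$
defined by placing $\cO_S$ in filtration degree zero. Bounding it is stronger than bounding the singular supports of the fibers. For example, it excludes degenerations such as $e^{z/s}$ at $s=0$. We will use the following classical fact.

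\begin{prop}[{\cite{SKK,HS}}]\label{isolated}
Let $f:Z_1\to Z_2$ be a smooth projective map of smooth varieties, $N$ a coherent complex of D-modules on $Z_1$, and $0\neq\xi\in T_z^*Z_2$. If the set
$$
\{z_1\in f^{-1}(z)\ |\ df_{z_1}^*\xi\in\on{SS}(N)\}
$$
has an isolated point, then $\xi\in\on{SS}(f_*N)$.
\end{prop}

Indeed, microlocalization commutes with proper direct image \cite{HS}, so the isolated point contributes a direct summand. A microlocally finite direct image is exact, and its support is the image of the support; see \cite[II.3.5]{SKK} and \cite[II.3.4]{Sch}.

The modules need not be holonomic. So the proposition also holds with coefficients in $\cO_S$: apply it to $N\otimes_{\cO_S}\mathcal{D}_S$, whose singular support is $\on{SS}(N)\times_ST^*S$.

\begin{prop}\label{nilpotent}
Let $S\to\cY$ be a map, and let $N$ be a coherent complex of $\mathcal{D}_\psi\otimes\cO_S$-modules. Suppose that $H_V(N)\simeq N\otimes_{\cO_S}V_\sigma$ for every $V\in\Rep(\Gcheck/Z)$. Then $\on{SS}(N)\subset\Nilp\times S$. In particular, $N$ is $\cO$-coherent on $\cB^{\on{vs}}\times S$.
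\end{prop}

\begin{proof}
The hypothesis implies that every point of $\on{SS}(H_VN)$ has zero component in $T^*U$. Suppose that $(E,\phi,s)\in\on{SS}(N)$, and that $\phi$ has a nonzero semisimple part $\phi_0$ at some $u\in U$. Let $L$ be the Levi subgroup centralizing $\phi_0$, and let $z$ be a coordinate at $u$. By successive approximation, we may trivialize $E$ on the disc so that $\phi\in\mathfrak{l}[[z]]dz$.

Choose $\lambda$ in the coroot lattice, central in $L$, with $\langle\lambda,\phi_0\rangle\neq0$. Let $E'$ be the modification of $E$ by $z^{-\lambda}$. Then $\phi$ is regular on $E'$. Take $V$ irreducible with extremal weight $\lambda$, so that the fiber of its Hecke correspondence over $(E',u)$ is $\overline{\on{Gr}}{}^\lambda$, and $E$ is the point $z^\lambda$.

The object $H_VN$ is the direct image of $N\widetilde\boxtimes\on{IC}_V$. Locally on the target, embed the correspondence in a projective bundle, and consider covectors $(E',\phi;u,\eta)$.

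The singular support of $\on{IC}_V$ is conormal to the orbits. So the pullback of our covector can lie in $\on{SS}(N\widetilde\boxtimes\on{IC}_V)$ at a point $E_1$ only if, on the stratum through $E_1$, it is the pullback of a Higgs field on $E_1$. The two Higgs fields then agree off $u$. Thus $E_1$ lies in the affine Springer fiber of $\phi$.

At the point $z^\lambda$, the correspondence is smooth and $\on{IC}_V$ is constant. Moving $u$ with $E$ fixed deforms $E'$ by the cocycle $\pm\lambda/z$, whose pairing with $\phi$ is $\pm\langle\lambda,\phi_0\rangle$. So the pullback does lie in the singular support at $z^\lambda$, for
$$
\eta=\pm\langle\lambda,\phi_0\rangle\,dz\neq0.
$$

We claim that $z^\lambda$ is isolated in the intersection of $\overline{\on{Gr}}{}^\lambda$ with the Springer fiber. The determinant of $\on{ad}\phi$ on $\mathfrak{g}/\mathfrak{l}$ is a unit. By the Iwasawa decomposition, the Springer fiber is therefore contained in $\on{Gr}_L$ \cite{KL}. If $z^\mu\in\overline{\on{Gr}}{}^\lambda$ lies in the same component of $\on{Gr}_L$ as $z^\lambda$, then $\mu-\lambda$ is orthogonal to $\lambda$, while $|\mu|\leq|\lambda|$. Hence $\mu=\lambda$. The $L[[z]]$-orbit of $z^\lambda$ is a point, so the claim follows.

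By Proposition \ref{isolated}, $(E',\phi;u,\eta;s)\in\on{SS}(H_VN)$. This is a contradiction.
\end{proof}

\subsection{Cleanness}

\sssec
Let $y$ be a closed point of an affine open subscheme of $\cB^{\on{vs}}$. We write $\delta_{y,!}$ and $\delta_{y,*}$ for the two extensions to $\cB$ of the twisted delta module at $y$. Both are holonomic objects of $\cC$. The point $y$ is not closed in $\cB$, so they might differ.

\begin{prop}\label{clean}
For general $y$, we have $\delta_{y,!}\simeq\delta_{y,*}$.
\end{prop}

\begin{proof}
Let $\cB'\to\cB_0$ be the $\mathbb{G}_a$-torsor of $(\ker\psi)$-level structures, so that $\cC$ is the category of $(\mathbb{G}_a,\exp)$-equivariant D-modules on $\cB'$. Let $\Delta$ be the diagonal of $\cB'$, and consider the constructible complex
$$
C=\on{cone}(\Delta_!\CC\to\Delta_*\CC).
$$

\emph{Step 1.} Let $\mathcal{F}$ be a complex of sheaves on $Z_1\times\mathbb{R}^m$, and let $p$ be the projection to the manifold $Z_1$. Then every point of the singular support of $\on{cone}(p_!\mathcal{F}\to p_*\mathcal{F})$ is a limit of the $T^*Z_1$-components of a sequence in $\on{SS}(\mathcal{F})$ that tends to infinity in $\mathbb{R}^m$.

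To see this, identify $\mathbb{R}^m$ with an open ball. The cone is the proper direct image of the cone between the two extensions of $\mathcal{F}$, which lives on the boundary. Conormals to the boundary have zero component in $T^*Z_1$. The claim now follows from the estimates for open embeddings and proper maps \cite[Theorem 6.3.1, Proposition 5.4.4]{KS}.

\emph{Step 2.} Write $\cB'=W/G^D$, where $W$ classifies additional trivializations along a finite set $D\subset U$. Choose $D$ so large that no nonzero homomorphism between adjoint bundles from $\cB_0$ vanishes on $D$. Then $W$ is a smooth separated algebraic space.

A point of $T^*W$ is a Higgs field with at most simple poles on $D$, which at $x_0$ lies in $(a\Psi+\mathfrak{i})\,dt/t$. The function $a$ is the moment map for $\mathbb{G}_a$.

Apply Step 1 to the constant sheaf on the graph of the action in $W\times W\times G^D$, using a closed embedding of $G^D$ in a vector space. We find that every point of $\on{SS}(C)$ is a limit of pairs
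$$
(\xi_m,-\gamma_m\xi_m),\qquad \xi_m\in T^*W,\quad \gamma_m\to\infty\text{ in }G^D.
$$
By curve selection, the same limit is reached along an arc. That is, there are $\xi(s),\xi'(s)\in T^*W(\CC[[s]])$ related by a non-integral $\gamma(s)\in G^D(\CC((s)))$.

If $a\neq0$ at the limit, both Higgs fields are generic at $x_0$. By Lemma \ref{elliptic}(c), the isomorphism between them extends, so $\gamma(s)$ is integral. This is a contradiction. Hence $a=0$ on $\on{SS}(C)$, and $C$ is constant along the $\mathbb{G}_a$-orbits in each factor \cite[Proposition 5.4.5]{KS}.

\emph{Step 3.} Let $y'\in\cB'$ be general, with image $y$. Then $y'\times\cB'$ is non-characteristic for $\Delta_*\CC$. By base change, we obtain a triangle
$$
\delta_{y',!}\longrightarrow\delta_{y',*}\longrightarrow C|_{y'\times\cB'}
$$
of regular holonomic complexes.

Now average along $\mathbb{G}_a$ against the exponential. On regular holonomic complexes, the $!$- and $*$-averages agree, because an exponential times a regular module extends cleanly across infinity. The third term averages to zero by Step 2. The first two give $\delta_{y,!}$ and $\delta_{y,*}$.
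\end{proof}

\section{The Equivalence}\label{Section equivalence}

\subsection{Construction of the Algebra $A$}

\sssec
The components of $\cB$ are indexed by the characters of $Z$. The resulting grading $\cC\to\cC\otimes\Rep(Z)$ is compatible with the grading of $\cR$ by central characters. By Proposition \ref{epi}(b), it is then compatible with the grading of $\cQ=\QCoh(\cY)\otimes\Rep(Z)$. Thus the neutral part $\cC^0$ is a $\QCoh(\cY)$-module, and
$$
\cC\simeq\cC^0\otimes\Rep(Z)
$$
as $\cQ$-modules. It suffices to construct a linear equivalence $\cC^0\simeq\QCoh(\cY)$.

\sssec
For $F,F'\in\cC^0$, let $\uHom(F,F')\in\QCoh(\cY)$ be the inner Hom. Fix $y$ in the neutral component as in Proposition \ref{clean}, and put $\delta=\delta_{y,!}=\delta_{y,*}$.

\begin{defn}
We set $A=\uHom(\delta,\delta)$. This is an associative algebra in $\QCoh(\cY)$.
\end{defn}

The derived endomorphisms of a delta module are the scalars, so
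\begin{equation}\label{sections}
\Gamma(\cY,A)=\on{End}(\delta)=\CC.
\end{equation}

\sssec
By Proposition \ref{Y}, the diagonal of $\cY$ is a regular closed embedding, and $\Delta^!\simeq\Delta^*[-2n]$. Tensoring $\Delta^*\dashv\Delta_*\dashv\Delta^!$ with $\cC^0$ gives a functor
$$
\coact:\cC^0\longrightarrow\cC^0\otimes\QCoh(\cY),\qquad \on{act}\dashv\coact\dashv\on{act}[-2n],
$$
where $\on{act}(F\boxtimes\mathcal{E})=\mathcal{E}\star F$ is the action. These adjunctions are linear over the last tensor factor. We also have $(\on{id}\otimes\Gamma)\circ\coact=\on{id}$.

If $F$ is compact, then $\coact(F)$ is compact, hence coherent. It satisfies the hypothesis of Proposition \ref{nilpotent}, because the two actions of $\QCoh(\cY)$ agree on it. Therefore
\begin{equation}\label{lisse}
\coact(F)\text{ is $\cO$-coherent on }\cB^{\on{vs}}\times\cY.
\end{equation}

\begin{prop}\label{duality}
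For compact $F\in\cC^0$, the complex $\uHom(\delta,F)$ is perfect, and
$$
\uHom(F,\delta)\simeq\uHom(\delta,F)^\vee.
$$
For $F=\delta$, this is an isomorphism $A\simeq A^\vee$ of right $A$-modules.
\end{prop}

\begin{proof}
Put $N=\coact(F)$, and let $N_y$ be its $\cO$-module restriction to $y\times\cY$. By \eqref{lisse}, $N_y$ is perfect. Since $\delta$ is both a $!$-extension and a $*$-extension, maps out of it and maps into it can be computed near $y$. The Koszul resolution of the delta module on an $n$-dimensional variety gives
\begin{align*}
\uHom(\delta,F)&=\uHom(\delta\boxtimes\cO_\cY,N)=N_y[-n],\\
\uHom(F,\delta)[-2n]&=\uHom(N,\delta\boxtimes\cO_\cY)=N_y^\vee[-n].
\end{align*}
Comparing the two lines proves the duality.

All these identifications commute with base change to an affine \'etale $S\to\cY$. There they are natural for endomorphisms of the image of $F$ in $\cC^0\otimes_{\QCoh(\cY)}\QCoh(S)$. For $F=\delta$, these endomorphisms form the algebra $A(S)$. This gives the $A$-linearity.
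\end{proof}

\subsection{$A$ is a Matrix Algebra}

\begin{lem}\label{right exact}
Let $i_\sigma:\on{pt}\to\LS_c$ be a point, and let $k_\sigma$ be the corresponding skyscraper on $\cY$. The monads $i_{\sigma*}\CC\star-$ and $k_\sigma\star-$ preserve ind-holonomic objects and are right t-exact on them.
\end{lem}

\begin{proof}
The restriction of $M(V,V')$ to $\LS_c\times\sigma$ acts by
$$
F\mapsto\Gamma_{\on{dR}}(U,H_V(F)\otimes V'_\sigma).
$$
On holonomic objects this is left t-exact, by Lemma \ref{Hecke}(b). The dual of this restriction acts by the left adjoint. On holonomic objects, the left adjoint is a twisted Hecke functor followed by $!$-direct image along $U$. So it preserves holonomicity, and by adjunction it is right t-exact.

By Proposition \ref{epi}(a), $i_{\sigma*}\CC$ is built from these duals by tensor products, retracts and colimits. Finally, $k_\sigma$ is a retract of $i_{\sigma*}\CC$.
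\end{proof}

\begin{prop}\label{bundle}
The complex $A$ is a vector bundle in degree zero.
\end{prop}

\begin{proof}
Since $A$ is perfect and self-dual, it suffices to show that each fiber $A_\sigma$ is connective. Put $N=k_\sigma\star\delta$, the fiber of $\coact(\delta)$ at $\sigma$. It is holonomic, it is $\cO$-coherent near $y$, and
$$
A_\sigma=\Hom(\delta,N)=N_y[-n].
$$
By Lemma \ref{right exact}, the truncation $N\to N'=N^{>-n}$ is a map of modules over the monad $k_\sigma\star-$. Since $N$ is the free module on $\delta$, the complex of module maps $N\to N'$ is $\Hom(\delta,N')=N'_y[-n]$. This lies in strictly positive degrees. So the truncation map is zero, and $N'=0$. Thus $A_\sigma$ is connective.
\end{proof}

\begin{thm}\label{matrix}
There is a nonzero vector bundle $\mathcal{E}$ on $\cY$ with $A\simeq\mathcal{E}nd(\mathcal{E})$.
\end{thm}

\begin{proof}
The rank of $A$ is constant because $\cY$ is connected, and it is positive by \eqref{sections}. Let $\lambda:A\to\cO_\cY$ be the image of $1$ under $A\simeq A^\vee$. By $A$-linearity, the pairing $(a,b)\mapsto\lambda(ab)$ is perfect.

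Let $\on{tr}:A\to\cO_\cY$ be the trace of left multiplication. It is a global section of $A^\vee\simeq A$. By \eqref{sections},
$$
\on{tr}=\kappa\lambda\quad\text{for some }\kappa\in\CC.
$$
We have $\on{tr}(1)=\on{rank}A\neq0$, so $\kappa\neq0$. The trace form is therefore nondegenerate on every fiber. The Jacobson radical of a finite-dimensional algebra lies in the kernel of its trace form, so every fiber of $A$ is semisimple.

It follows that $A$ is a separable $\cO_\cY$-algebra. In other words, its center is finite \'etale over $\cY$, and $A$ is Azumaya over its center. Since $\cY$ is simply connected, the center is a product of copies of $\cO_\cY$. By \eqref{sections} there is only one copy. So $A$ is an Azumaya algebra on $\cY$, and it is split by Proposition \ref{Y}.
\end{proof}

\subsection{$\mathbb{L}_G^\psi$ is an Equivalence}

\sssec
Define
$$
\mathbb{L}_G^\psi:\cC^0\longrightarrow\QCoh(\cY),\qquad F\mapsto\uHom(\delta,F)\otimes_A\mathcal{E}.
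$$
This functor is continuous and linear, because $\delta$ is compact and $\QCoh(\cY)$ is rigid. Let $\cC'\subset\cC^0$ be the submodule category generated by $\delta$. By the Barr--Beck theorem, $\uHom(\delta,-)$ identifies $\cC'$ with right $A$-modules. By Theorem \ref{matrix}, $\mathbb{L}_G^\psi$ restricts to an equivalence $\cC'\simeq\QCoh(\cY)$.

\begin{proof}[Proof of Theorem \ref{Theorem main}]
We must show that $\cC'=\cC^0$. By Lemma \ref{generators}, it suffices to show that $\cC'$ contains $F=\on{ind}(\mathcal{V})$, for every vector bundle $\mathcal{V}$ on the neutral component of $\cB_0$. Consider the triangle
$$
F'\longrightarrow F\longrightarrow F'',\qquad F'\in\cC',\quad \uHom(\delta,F'')=0.
$$
Since $\uHom(\delta,F)$ is perfect, $F'$ is compact, and hence so is $F''$. Proposition \ref{duality} gives $\uHom(F'',\delta)=0$. Therefore $\Hom(F'',F'[1])=0$, and $F''$ is a direct summand of $F$.

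The complex $\coact(F'')$ restricts to zero on $y\times\cY$. By \eqref{lisse}, it is $\cO$-coherent on $\cB^{\on{vs}}\times\cY$, and it has a twisted connection along the first factor. The neutral component of $\cB^{\on{vs}}$ is connected, so all its fibers there vanish. By Nakayama's lemma, it vanishes on $\cB^{\on{vs}}\times\cY$. Taking sections along $\cY$, we see that $F''$ vanishes on the dense open $\cB^{\on{vs}}$.

But $F$ is torsion-free by \S\ref{torsion-free}, and $F''$ is a summand of it. Hence $F''=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary}]
By Proposition \ref{epi}(b) and Theorem \ref{Theorem main}, the category of eigen-objects is
$$
\Fun_{\cR}(\on{Vect}_\sigma,\cC)=\Fun_{\cQ}(\on{Vect}_\sigma,\cQ)\simeq\on{Vect}.
$$
This is the category of modules over the monad $i_{\sigma*}\CC\star-$. Its generator corresponds under $\mathbb{L}_G^\psi$ to $i_{\sigma*}\CC$, which is perfect and contains every character of $Z$. So the generator is coherent and nonzero on every component. By Proposition \ref{nilpotent} it has nilpotent singular support, and so it is holonomic.

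By Lemma \ref{right exact}, its lowest nonzero cohomology module is again an eigen-object, hence a sum of shifts of the generator. The generator is therefore concentrated in one degree.
\end{proof}

\end{document}
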